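# From localization to quantum ergodicity at a crossing of two integrable Hamiltonian flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $2\times2$ semiclassical systems in $n$ degrees of freedom, formed by two generic integrable Hamiltonians with crossing energy surfaces and an interaction of size $\varepsilon$. We prove that the eigenfunctions undergo a transition at $\varepsilon=h^{n/2}$. Below this threshold, almost all of them are states of a single invariant torus. Above it, they mix the two levels and, under a connectivity condition, equidistribute on both energy surfaces. In particular, an interaction of size $h$, which is perturbative in dimension one, produces quantum ergodicity in every dimension $n\ge3$. The proof combines a local randomization with a resolvent expansion over self-avoiding paths of tori.

## 1. Introduction

### 1.1. Main results

Our subject is the behavior, as $h\to0$, of the eigenfunctions of
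$$
\mathscr P=\begin{pmatrix}P_1&\varepsilon Q\\ \varepsilon Q^*&P_2\end{pmatrix}\quad\text{on }L^2(\mathbb R^n;\mathbb C^2),
$$
whose entries are defined as follows.

- $\mathbf A_1$ is the $n$-tuple of operators $\frac12((hD_{x_l})^2+x_l^2)$, and $\mathbf A_2=U\mathbf A_1U^*$. Here $U$ is the time-one propagator of a smooth real Hamiltonian, possibly time-dependent, whose derivatives of order $\ge2$ are bounded. The principal symbols are $\mathbf a_1$ and $\mathbf a_2=\mathbf a_1\circ\kappa^{-1}$, where $\kappa$ is the time-one flow.
- $P_j=F_j(\mathbf A_j)$ is an integrable well in Birkhoff normal form, with principal symbol $p_j=F_j\circ\mathbf a_j$. Its eigenfunctions are indexed by $\alpha\in h(\mathbb N+\frac12)^n$ and concentrate on the tori $\mathbb T_j(\alpha)=\mathbf a_j^{-1}(\alpha)$.
- $Q=1_B(\mathbf A_1)\,q^w\,1_B(\mathbf A_2)$, where $B=[0,R]^n$, $q\in C_c^\infty(\mathbb R^{2n})$ and $\mathbf a_j(\operatorname{supp}q)\subset[0,R)^n$. Thus $Q=q^w+O(h^\infty)$.

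We impose two conditions.

**Condition 1** (Finite contact of the fibrations). The function $\Delta=\det(\{a_{1,l},a_{2,l'}\})_{l,l'}$ vanishes at most to finite order at each point of $\operatorname{supp}q$.

**Condition 2** (Generic normal forms). For arbitrary fixed real smooth functions $F_j^0$,
$$
F_j(\alpha)=F_j^0(\alpha)+\operatorname{Re}\sum_{m\in\mathbb Z^n}s_m\,\xi_{j,m}\,e^{i\pi m\cdot\alpha/2R}.
$$
The $\xi_{j,m}$ are independent standard complex Gaussians, $s_m=O(\langle m\rangle^{-\infty})$, and $s_m\ge c\exp(-C\log^2\langle m\rangle)$.

The functions $F_j$ are smooth and **independent of $h$**, and the interaction is **deterministic**.

Let $\mathcal B=B_1\sqcup B_2$ consist of one copy of $B$ for each level, and view $F=(F_1,F_2)$ as a function on $\mathcal B$. The indices $\alpha$ lying in $\mathcal B$ are called *sites*. The corresponding uncoupled eigenfunctions $\varphi_\alpha$ span an invariant subspace of dimension $\sim2R^nh^{-n}$, outside which the interaction vanishes. We restrict $\mathscr P$ to this subspace. Let $(E_k,\psi_k)$ be any measurable orthonormal eigenbasis, and put $\psi_k(\alpha)=\langle\psi_k,\varphi_\alpha\rangle$.

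**Problem 1:** For which $\varepsilon$ do the $\psi_k$ remain close to the $\varphi_\alpha$?

**Problem 2:** How are they distributed when they do not?

**Theorem 1** (Localization). *For $n\ge1$, $\varepsilon>0$ and $h\le1/2$,*
$$
\mathbb E\;h^n\sum_k\Big(1-\max_\alpha|\psi_k(\alpha)|^2\Big)\le C\varepsilon h^{-n/2}\log(1/h).
$$

This is the elementary half of the transition. To state the other half, let $d\theta$ be the invariant probability measure on a torus. For $\alpha\in B_j$, set
$$
\mathcal Lu(\alpha)=2\pi\int_{\mathbb T_j(\alpha)}|q|^2\,\delta(p_1-p_2)\,\big(u_{3-j}\circ\mathbf a_{3-j}-u_j(\alpha)\big)\,d\theta. \tag{1.1}
$$
This operator generates jumps between intersecting tori of equal energy. Almost surely it is self-adjoint and nonpositive on $L^2(\mathcal B)$ (Section 2.2). Let $\mathsf P$ be the orthogonal projection onto $\ker\mathcal L$. For a Hermitian matrix symbol $a\in C_b^\infty$, put
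$$
\bar a(\alpha)=\int_{\mathbb T_j(\alpha)}a_{jj}\,d\theta\quad(\alpha\in B_j),\qquad
\langle a\rangle_E=\frac{\int_{\mathcal B}\bar a\,\delta(F-E)}{\int_{\mathcal B}\delta(F-E)}.
$$
The last quantity is the Liouville average over the union of the two energy surfaces.

**Definition.** An open interval $I$ is *irreducible* if:

(a) $\partial_lF_j>0$ on $B$ and $F_j(0)<E<F_j(R\mathbf e_l)$, for all $j,l$ and all $E\in I$;

(b) every element of $\ker\mathcal L$ is a function of $F$ on $F^{-1}(I)$.

**Theorem 2** (Mixing of the levels and quantum ergodicity). *Let $n\ge2$ and*
$$
\varepsilon=h^\nu,\qquad 1-\frac1{8n}<\nu<\frac n2. \tag{1.2}
$$
*(i) For every $a$, up to an error tending to zero in probability,*
$$
h^n\sum_k|\langle a^w\psi_k,\psi_k\rangle|^2\le\|\mathsf P\bar a\|_{L^2(\mathcal B)}^2.
$$
*(ii) Let $I'$ be a compact subinterval of $I$. On the event that $I$ is irreducible,*
$$
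h^n\sum_{E_k\in I'}\big|\langle a^w\psi_k,\psi_k\rangle-\langle a\rangle_{E_k}\big|^2\longrightarrow0\quad\text{in probability}.
$$

**Remark 1.1.** Write $\psi_k=(\psi_{k,1},\psi_{k,2})$. Part (i) with $a=\operatorname{diag}(1,0)$ gives, asymptotically,
$$
h^n\sum_k\|\psi_{k,1}\|^2\|\psi_{k,2}\|^2\ge\|(1-\mathsf P)1_{B_1}\|^2.
$$
The right side is almost surely positive whenever $q\ne0$ somewhere on $\{p_1=p_2\}$. So the exponent $n/2$ in Theorem 1 is **sharp** for every $n\ge2$. In case (ii), almost every eigenfunction is shared between the levels in the ratio of their Liouville volumes.

The same proof describes the dynamics. Functions on $\mathcal B$ act as diagonal operators in the basis $(\varphi_\alpha)$.

**Theorem 3** (Long-time dynamics). *Assume (1.2), and let $f,g\in C(\mathcal B)$. In probability, and locally uniformly in $T\ge0$,*
$$
h^n\operatorname{tr}\big(f\,e^{-iT\mathscr P/\varepsilon^2}g\,e^{iT\mathscr P/\varepsilon^2}\big)\longrightarrow\int_{\mathcal B}f\,e^{T\mathcal L}g.
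$$

The physical time here is $Th^{1-2\nu}$. It can be taken within any small power of $h$ of the Heisenberg time $h^{1-n}$.

**Remark 1.2.** We do not treat the critical exponent $\nu=n/2$, which includes $\varepsilon=h$ in dimension two. The lower bound in (1.2) is a limitation of the method. Genericity refers to the normal forms, and nothing is claimed for Schrödinger operators with generic potentials.

### 1.2. Motivations and context

Higuchi, Louatron and Taira [HLT] solved the microlocal Cauchy problem at a crossing of contact order $m$, for $n=1$ and $\varepsilon=h$, in order to describe eigenstates and resonant states. Their transfer matrix is $I+O(h^{1/(m+1)})$. For two one-dimensional wells crossing transversally, Assal and Fujiié [AF] showed that the eigenvalues move by $O(h^{3/2})$, much less than their spacing.

Theorem 2 shows that this perturbative picture of the eigenstates fails for $n\ge3$. One passage through the crossing transfers little mass, but the populations are exchanged in a time $h^{-1}$. Individual eigenfunctions are resolved only at the much longer time $h^{1-n}$. The comparison of these scales goes back to Bixon and Jortner [BJ], and Heller [He] found that hopping between surfaces is enough to cause strong mixing of levels. To our knowledge, the transition had not been proved for any semiclassical system with fixed smooth symbols. The closest mathematical results are of two kinds.

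- Quantum ergodicity for systems was proved by Bolte and Glaser [BG] for separated levels with ergodic dynamics. Jakobson, Safarov and Strohmaier [JSS] treated ray splitting, where the branching probabilities are of order one. These works, like the surface hopping theorem of [FL], use propagation over bounded times.
- The same transition occurs in the Rosenzweig–Porter model; see von Soosten and Warzel [SW], Benigni [Be], and Cipolloni, Erdős and Henheik [CEH]. A two-band rate equation is studied in [BV]. There the interaction has independent random entries, and for Wigner interactions the conclusions are finer than ours. Here only the diagonal is random, and it is determined up to $O(h^\infty)$ by $h^{-\delta}$ random numbers, for any $\delta>0$.

Several of our tools have precedents. Random integrable Hamiltonians were used by Sinai [Si] and Major [Ma]. Averaging against a Cauchy law is due to Lloyd [Ll]. Self-avoiding expansions appear in Anderson's paper [An]. Self-energy renormalization and the separation into ladder, crossing and recollision terms follow Erdős, Salmhofer and Yau [EY, ESY]. The last step is the usual time-averaging proof of quantum ergodicity [Zw, Chapter 15].

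### 1.3. The example of two displaced wells

Let $U$ be the translation by $d\in\mathbb R^n$, with all $d_l\ne0$, and let $F_j^0(\alpha)=\omega\cdot\alpha$, with all $\omega_l>0$. Then $\Delta=\pm\prod d_l\xi_l$, so Condition 1 holds. Choose a bounded interval $I$ of positive energies, high enough that
$$
\sum\omega_l|d_l|\sqrt{2\alpha_l}>\tfrac12\sum\omega_ld_l^2\quad\text{whenever }\omega\cdot\alpha\in\bar I.
$$
Take $q=1$ near the corresponding energy surfaces, and take $R$ large.

We claim that $I$ is irreducible when $\|F-F^0\|_{C^1(\mathcal B)}$ is small. This event has probability close to one if the $s_m$ are multiplied by a small constant.

Property (a) is clear. On a torus with energy in $I$ and all $\alpha_l>0$, the function $p_1-p_2$ depends only on $x$ and changes sign. It therefore vanishes at a point where all $\xi_l>0$. Near that point $(\mathbf a_1,\mathbf a_2)$ are coordinates. By (2.2) below, any $u\in\ker\mathcal L$ satisfies $u_1(\alpha)=u_2(\beta)$ almost everywhere on $\{F_1(\alpha)=F_2(\beta)\}$ in these coordinates. Hence $u_1$ and $u_2$ are locally the same function of the energy. The level sets of $F_j$ in the open orthant are connected, which gives (b).

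Thus, for $n\ge3$, two slightly anharmonic displaced wells with constant interaction $h$ are quantum ergodic in $I$, although both flows are integrable.

### 1.4. Notation

We put $N=h^{-n}$, $\eta=\varepsilon^2$ and $\lambda=\log(1/h)$. Distances in $B_j$ are measured in the maximum norm, and $|\alpha-\beta|=1$ for sites on different levels. For $n\ge2$,
$$
\sum_{\beta:\,0<|\alpha-\beta|\le r}|\alpha-\beta|^{-1}\le CNr^{n-1}. \tag{1.3}
$$
For $n=1$ there is an extra factor $\lambda$.

The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. We write $X=O_P(Y)$ if $X/Y$ is bounded in probability, and $X=o_P(Y)$ if it tends to zero in probability. We write $X\lessapprox Y$ if $X\le C_\delta h^{-\delta}Y$ for every $\delta>0$. The positive constants $c,C$ may vary from line to line.

## 2. Preliminaries

In the basis $(\varphi_\alpha)$, the operator $\mathscr P$ is the matrix
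$$
H=D+\varepsilon W,\qquad D=\operatorname{diag}(D_\alpha),\quad D_\alpha=F(\alpha).
$$
The matrix $W$ is deterministic and Hermitian, connects only sites on different levels, and satisfies $\|W\|\le C$.

### 2.1. Matrix elements of the interaction

Partition $\mathcal B$ into cubes of side $\ell$, where $1/\ell$ is at most a fixed power of $\lambda$. Call a pair of cubes *$\Lambda$-flat* if $|W_{\alpha\beta}|^2\le\Lambda/N$ on it. The following proposition is proved in Appendix A.

**Proposition 2.1.** *(i) One has $\langle a^w\varphi_\alpha,\varphi_\alpha\rangle=\bar a(\alpha)+O(h^{1/2})$. There is $M$ such that, for sites $\alpha\in B_j$ and smooth $f$ on $B_{3-j}$,*
$$
\sum_\beta|W_{\alpha\beta}|^2f(\beta)=\int_{\mathbb T_j(\alpha)}|q|^2f\circ\mathbf a_{3-j}\,d\theta+O(h^{1/2}\|f\|_{C^M}).
$$
*(ii) There is $c_0\in(0,1]$ such that, for $1\le\Lambda\le1/\ell$,*
$$
\sum_{\text{pairs that are not }\Lambda\text{-flat}}|W_{\alpha\beta}|^2\le CN\Lambda^{-c_0}. \tag{2.1}
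$$

### 2.2. The jump operator

Almost surely, $\nabla F_j\neq0$ almost everywhere. By Condition 1, the maps $(\mathbf a_j,p_1-p_2)$ are then submersions almost everywhere on $\operatorname{supp}q$. By the coarea formula, for almost every $\tau$ the measure $|q|^2\delta(p_1-p_2-\tau)\,dx\,d\xi$ is finite and has absolutely continuous images under both $\mathbf a_j$. The constant Fourier coefficient of $F_1$ has a density, so this holds almost surely for $\tau=0$.

Consequently
$$
(2\pi)^{1-n}\int|q|^2\,\delta(p_1-p_2)\,|u_1\circ\mathbf a_1-u_2\circ\mathbf a_2|^2\,dx\,d\xi \tag{2.2}
$$
is a Dirichlet form. It is finite on $L^\infty$, and closed on its maximal domain by Fatou's lemma. We define $\mathcal L$ as its generator. Its resolvent preserves $L^\infty$. Formula (1.1) maps $L^\infty$ to $L^1$ and agrees with the generator on bounded elements of its domain.

### 2.3. Elementary spectral estimates

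The next two lemmas remain valid when an independent random function is added to $F$.

**Lemma 2.2.** *Each $D_\alpha$ has a density bounded by $C$. For $\beta\ne\alpha$, the conditional density of $D_\beta$ given $D_\alpha$ is bounded by $C/|\alpha-\beta|$.*

*Proof.* The two levels are independent. Each $F_j$ contains independent Gaussian multiples of $1$ and of $\beta\mapsto\sin(\pi(\beta_l-\alpha_l)/2R)$. The latter function vanishes at $\alpha$, and has modulus at least $c|\alpha-\beta|$ at $\beta$ for a suitable $l$. ∎

**Lemma 2.3.** *For $t,\mu>0$,*
$$
\mathbb E\|(e^{-itH}-e^{-itD})\varphi_\alpha\|^2\le C\eta t,\qquad
\mathbb E\sum_{|E_k-D_\alpha|\ge\mu}|\psi_k(\alpha)|^2\le C\eta/\mu.
$$

*Proof.* Suppose $\alpha\in B_1$. Write $H=H'+\tau1_{B_2}$, where $\tau$ is the random constant term of $F_2$, and condition on $H'$. The first quantity is the mean of the nonnegative function
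$$
2-2\operatorname{Re}\,e^{itD_\alpha}\langle e^{-itH}\varphi_\alpha,\varphi_\alpha\rangle.
$$
Up to a constant factor, we may therefore replace the Gaussian law of $\tau$ by the Cauchy law.

The propagator is bounded and holomorphic for $\operatorname{Im}\tau\le0$, so its Cauchy mean is its value at $\tau=-i$. For this contractive evolution, Duhamel's formula gives $\|u_2(t)\|\le C\varepsilon$, and then $\|u_1(t)-e^{-itD_\alpha}\varphi_\alpha\|\le C\varepsilon^2t$. This proves the first bound. Averaging it over $t\in[0,2/\mu]$ gives the second. ∎

*Proof of Theorem 1.* Let $\mu=\varepsilon h^{n/2}$. Call $\alpha$ isolated if $|D_\alpha-D_\beta|>2\mu$ for all $\beta\ne\alpha$. By Lemma 2.2, the expected number of non-isolated sites is at most $C\mu N^2\lambda$.

For each $k$, at most one isolated site satisfies $|E_k-D_\alpha|\le\mu$. The matrix $(|\psi_k(\alpha)|^2)$ is doubly stochastic. By Lemma 2.3, its sum over all other pairs $(k,\alpha)$ has mean at most $C\mu N^2\lambda+CN\eta/\mu$. ∎

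### 2.4. Outline of the proof of Theorems 2 and 3

From now on we assume (1.2). In Section 3, we add to $F$ a small field with a short range of dependence, which asymptotically does not change its law. In Section 4, we approximate the resolvent at distance $\eta$ from the real axis by a sum over paths that never return near an earlier site.

The key point is that a long stay at a site distinguishes it even from its nearest lattice neighbors, although $F$ is smooth. Two paths then interfere only if they visit exactly the same sites. In Section 5, we identify the surviving terms with the jump process and deduce the theorems.

## 3. Reduction to a locally randomized model

Fix $s>0$. For $f,g\in C(\mathcal B)$, define
$$
\mathcal C_h(F)=\frac1N\int_0^\infty e^{-sT}\operatorname{tr}\big(fe^{-iTH/\eta}ge^{iTH/\eta}\big)\,dT,\qquad
\mathcal C(F)=\int_{\mathcal B}f\,(s-\mathcal L)^{-1}g.
$$

**Proposition 3.1.** *$\mathcal C_h(F)\to\mathcal C(F)$ in probability.*

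We choose the parameters
$$
\Lambda=\lambda^{3/c_0},\qquad\ell\asymp\Lambda^{-2}\lambda^{-5}\quad(R/\ell\in\mathbb N),\qquad
\sigma=e^{-(\log\lambda)^3},\qquad k_0=\lceil\lambda^{1-c_0/8}\rceil.
$$
Then $\sigma^{-Ck_0}\lessapprox1$. We shall often use this to discard products of $O(k_0)$ factors, each at most $\sigma^{-C}$.

Let $\chi\ge0$ be of Gevrey class $2$, supported in $[-2,2]^n$ and positive on $[-1,1]^n$. Independently on each level, put
$$
\phi(\alpha)=\sum_{l\in\mathbb Z^n}\chi(\alpha/\ell-l)\,\mathsf p_l(\alpha/\ell-l).
$$
Here the $\mathsf p_l$ are polynomials of degree at most two with independent standard Gaussian coefficients, indexed by $l$ modulo $4R/\ell$. After dividing $\chi$ by a periodic function, each $\phi(\alpha)$ has variance one. The restrictions of $\phi$ to subsets of $\mathcal B$ at mutual distances greater than $4\ell$ are independent.

**Lemma 3.2.** *To prove Proposition 3.1, it suffices to show that $\mathcal C_h(F+\sigma\phi)\to\mathcal C(F)$ in probability.*

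*Proof.* The Fourier coefficients satisfy $\mathbb E|\hat\phi(m)|^2\le Ce^{-c|\ell m|^{1/2}}$. By Condition 2,
$$
\sigma^2\,\mathbb E\sum_m|\hat\phi(m)|^2s_m^{-2}\le\sigma^2e^{C\log^2\ell}\longrightarrow0.
$$
By the Cameron–Martin formula, the total variation distance between the laws of $F+\sigma\phi$ and $F$ tends to zero.

Also, $\sigma\phi\to0$ uniformly, in probability. Approximate the bounded measurable functional $\mathcal C$ in $L^1$ by continuous functionals. This gives $\mathcal C(F+\sigma\phi)-\mathcal C(F)=o_P(1)$. The hypothesis thus implies $(\mathcal C_h-\mathcal C)(F+\sigma\phi)=o_P(1)$, and the total variation bound transfers this to $F$. ∎

Until the end of Section 5.2, we take $D_\alpha=F(\alpha)+\sigma\phi(\alpha)$.

## 4. Resolvent expansion for the reduced model

Let $E$ be uniformly distributed on a fixed interval $[-E_*,E_*]$, independently of $F$ and $\phi$. Write $\mathbb E_\phi$ for the expectation in $\phi$ alone, and put
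$$
z=E+is\eta/2,\qquad G=(H-z)^{-1},\qquad w_\alpha=|D_\alpha-z|^{-1},\qquad
\|X\|_w^2=\sum_{\beta,\alpha}w_\beta|X_{\beta\alpha}|^2.
$$
Write $\alpha\sim\beta$ if their cubes are at distance at most $10\ell$. Since $N\eta\ge h^{-c}$, Lemma 2.2 and (1.3) give
$$
\mathbb Ew_\alpha\le C\lambda,\qquad
\mathbb Ew_\alpha w_\beta\le\frac{C\lambda^2}{|\alpha-\beta|+\eta},\qquad
\mathbb E\sum_{\alpha\sim\beta}w_\alpha w_\beta\le CN^2\lambda^2\ell. \tag{4.1}
$$
We also fix
$$
b=\frac1{4n},\qquad t_0=h^{-1-2b},\qquad\vartheta=1+\eta h^{-2}.
$$
By (1.2), both $\vartheta h^b$ and $\eta t_0\vartheta$ are $O(h^c)$.

### 4.1. The approximate resolvent

Let $V$ equal $W$ on $\Lambda$-flat pairs of cubes, and zero elsewhere. For $\operatorname{Im}\zeta>0$, let
$$
m_\alpha(\zeta)=\mathbb E_\phi(D_\alpha-\zeta)^{-1}=i\int_0^\infty e^{-it(F(\alpha)-\zeta)-\sigma^2t^2/2}\,dt.
$$
This function extends to the real axis, with $|m_\alpha|\le C/\sigma$ and $|m'_\alpha|\le\sigma^{-2}$. The number $\rho_\alpha=\pi^{-1}\operatorname{Im}m_\alpha(E)$ is the density of $D_\alpha$ at $E$ given $F$. For each $E$, its mean over $F$ is at most $C$. Define the following quantities, which do not depend on $\phi$:
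$$
\Sigma_\alpha=\sum_\beta|V_{\alpha\beta}|^2m_\beta(E),\qquad
e_\alpha=s+2\operatorname{Im}\Sigma_\alpha,\qquad
r_\alpha=\frac{2\pi\rho_\alpha}{e_\alpha},\qquad
\zeta_\alpha=z+\eta\Sigma_\alpha.
$$
We have $|\Sigma_\alpha|\le C/\sigma$. Since $|m_\beta(E)|\le\mathbb E_\phi w_\beta+1$, we also have $\max_\alpha|\Sigma_\alpha|=O_P(\Lambda\lambda)$.

Split $(D_\alpha-\zeta_\alpha)^{-1}=S_\alpha+L_\alpha$ into short and long times:
$$
S_\alpha=i\int_0^{t_0}e^{-it(D_\alpha-\zeta_\alpha)}dt,\qquad
L_\alpha=i\int_{t_0}^\infty e^{-it(D_\alpha-\zeta_\alpha)}dt=\frac{e^{-it_0(D_\alpha-\zeta_\alpha)}}{D_\alpha-\zeta_\alpha}.
$$
The identity $\mathbb E_\phi|D_\alpha-\zeta|^{-2}=\operatorname{Im}m_\alpha(\zeta)/\operatorname{Im}\zeta$, the bound on $m_\alpha'$ and Plancherel's formula give
$$
\eta\mathbb E_\phi|L_\alpha|^2\le r_\alpha+C\eta\sigma^{-3},\qquad
\mathbb E_\phi S_\alpha=m_\alpha(E)+O(\eta\sigma^{-3}),\qquad
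\mathbb E_\phi|S_\alpha|^2\le Ct_0/\sigma. \tag{4.2}
$$
Since $|\zeta_\alpha-z|\le1/t_0$ and $\operatorname{Im}\zeta_\alpha=\eta e_\alpha/2$, we have pointwise
$$
|S_\alpha|\le3w_\alpha,\qquad
\eta e_\alpha|L_\alpha|^2\le2|D_\alpha-\zeta_\alpha|^{-1}\le C(1+|\Sigma_\alpha|)w_\alpha. \tag{4.3}
$$

A *path* $\gamma=(\alpha_0,\dots,\alpha_k)$ has length $|\gamma|=k$. Its amplitude and its weight are
$$
A(\gamma)=L_{\alpha_0}\prod_{i=1}^k\big(-\varepsilon V_{\alpha_i\alpha_{i-1}}L_{\alpha_i}\big),\qquad
\varpi(\gamma)=r_{\alpha_0}\prod_{i=1}^k|V_{\alpha_i\alpha_{i-1}}|^2r_{\alpha_i}.
$$
The matrix $\mathcal T=(|V_{\alpha\beta}|^2r_\beta)$ satisfies $\mathcal Te=e-s$, so $\sum_k\mathcal T^k1=e/s$. Therefore
$$
\sum_{\gamma\text{ ending at }\alpha}\varpi(\gamma)=\frac{2\pi\rho_\alpha}s,\qquad
\sum_\gamma|\gamma|\,\varpi(\gamma)=\frac{4\pi^2}{s^2}\sum_{\alpha,\beta}\rho_\alpha|V_{\alpha\beta}|^2\rho_\beta=O_P(N). \tag{4.4}
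$$
The second identity follows by marking an edge.

A path is *admissible* if $k\le2k_0$ and $\alpha_i\not\sim\alpha_{i'}$ for $i\ne i'$. We write $\beta\sim\gamma$ if $\beta\sim\alpha_i$ for some $i$. Both notions depend only on cubes, and the number of admissible sequences of cubes is $\lessapprox1$.

Define $\Phi_k$ by letting $(L\Phi_k)_{\beta\alpha}$ be the sum of $A(\gamma)$ over admissible paths of length $k$ from $\alpha$ to $\beta$. In particular $\Phi_0=I$. With $\theta_k=\min(1,(2-k/k_0)_+)$, set
$$
\Psi=\Psi_L+\Psi_S,\qquad\Psi_L=\sum_{k\ge0}\theta_kL\Phi_k,\qquad\Psi_S=\sum_{k\ge0}\theta_{k-1}S\Phi_k.
$$

**Proposition 4.1.** *$\|G-\Psi\|_1=o_P(N)$.*

Three lemmas precede its proof.

### 4.2. Oscillation within one cube

Put $J(\alpha,\beta)=\vartheta/|\alpha-\beta|$ for $\alpha\neq\beta$, and $J(\beta,\beta)=1/\eta$.

**Lemma 4.2.** *(i) Let $\mathcal S$ be a set of sites other than $\alpha$. Suppose at most two of them are within $4\ell$ of $\alpha$, and at most one is within $h^b$. Then*
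$$
\big|\mathbb E_\phi[L_\alpha\mid\phi|_{\mathcal S}]\big|\le\exp(-h^{-c}).
$$
*(ii) For numbers $y_\alpha$ supported in one cube, and any site $\beta$,*
$$
\eta\mathbb E_\phi\Big|\sum y_\alpha L_\alpha\Big|^2\le\frac C\sigma\sum|y_\alpha|^2,\qquad
\eta\mathbb E_\phi\,w_\beta\Big|\sum y_\alpha L_\alpha\Big|^2\lessapprox\sum|y_\alpha|^2J(\alpha,\beta).
$$

*Proof.* (i) Choose $l$ with $|\alpha/\ell-l|\le1/2$. There is a product of at most two affine functions, with bounded coefficients, that vanishes at the nearby points of $\mathcal S$ and has modulus at least $h^{1+b}$ at $\alpha$. Integrate over the Gaussian component of $\mathsf p_l$ along this polynomial. This leaves $\phi|_{\mathcal S}$ unchanged and gives the bound
$$
\int_{t_0}^\infty e^{-c\sigma^2h^{2+2b}t^2}dt\le\exp(-h^{-c}).
$$

Using only one affine function shows that, given $F$ and $D_\alpha$, the density of $D_\beta$ is at most $C/(\sigma|\alpha-\beta|)$. Hence
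$$
\mathbb E_\phi w_\beta\lessapprox1,\qquad
\mathbb E_\phi w_\alpha w_\beta+\eta\mathbb E_\phi w_\beta|L_\alpha|^2\lessapprox(|\alpha-\beta|+\eta)^{-1}. \tag{4.5}
$$

(ii) The first bound follows from (i) and (4.2). For the second, split the sum into the term $\alpha=\beta$, the part $|\alpha-\beta|>h^b$, and $O(\lambda)$ dyadic parts $|\alpha-\beta|\asymp d$ with $h\le d\le h^b$. The first two are covered by (i) and (4.5).

For a dyadic part, choose $l$ with $|\beta/\ell-l|\le1/2$. Integrate first over the component of $\mathsf p_l$ in the space of polynomials vanishing at $\beta/\ell-l$. This does not change $w_\beta$. Write
$$
u=\alpha-\beta,\qquad u'=\alpha'-\beta,\qquad v=t\chi(\alpha/\ell-l)u,\qquad v'=t'\chi(\alpha'/\ell-l)u'.
$$
The conditional mean of $L_\alpha\overline{L_{\alpha'}}$ is bounded in modulus by
$$
\iint_{t,t'\ge t_0}e^{-s\eta(t+t')/2}\exp\Big(-c\sigma^2\big(|v-v'|^2+|v\otimes u-v'\otimes u'|^2\big)\Big)\,dt\,dt'.
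$$
Up to $O(h^\infty)$, we may assume that both differences are at most $\sigma^{-2}$.

Fix $\alpha$ and $t$. The first restriction places $u'$ within $C\sigma^{-2}/t_0<h$ of the line $\mathbb Ru$. The two together give $|v\otimes(u-u')|\le C\sigma^{-2}$, so $|u-u'|\lessapprox1/(td)$. There are thus $\lessapprox1+1/(thd)$ possible sites $\alpha'$. For each of them, $t'$ lies in an interval of length $\lessapprox1/d$. The row sums are therefore
$$
\lessapprox\frac1d\int_{t_0}^\infty e^{-s\eta t/2}\Big(1+\frac1{thd}\Big)dt\lessapprox\frac\vartheta{\eta d}.
$$
Apply Schur's test, and then $\mathbb E_\phi w_\beta\lessapprox1$. ∎

### 4.3. Estimates for sums over paths

**Lemma 4.3.** *Fix a site $\beta$ and an admissible sequence of $k+1$ cubes. Let $\gamma$ range over paths through this sequence. Suppose the family of coefficients $K(\gamma)$ is independent of the restriction of $\phi$ to these cubes and to $\beta$. Then*
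$$
\eta\mathbb E_\phi\,w_\beta\Big|\sum_\gamma K(\gamma)A(\gamma)\Big|^2\lessapprox N^{-k}\sum_\gamma\mathbb E_\phi|K(\gamma)|^2\,\max_iJ(\alpha_i,\beta).
$$
*Without the factor $w_\beta$, the bound holds with $J=1$, and only independence from the cubes is needed.*

*Proof.* The cubes are independent, and $\beta$ is within $4\ell$ of at most one of them. So the Gram matrix of the products $\prod L_{\alpha_i}$ is a tensor product of matrices bounded in Lemma 4.2(ii). It remains to use $|V_{\alpha\alpha'}|^2\le\Lambda/N$. ∎

The next lemma has no multiplicative loss.

**Lemma 4.4.** *Let $K(\beta,\gamma)$ be independent of $\phi$ and supported on admissible paths. For fixed $\beta$ and a fixed sequence of cubes, assume that*
$$
K=\prod_{i=0}^ky_i(\alpha_i),\qquad|y_i|\le1\ \ (i<k),\qquad\|y_k\|_{\ell^2}\le C.
$$
*Let $\omega_\beta=1$ or $\omega_\beta=w_\beta$. In the second case, assume that $K=0$ when a vertex is within $h^b$ of $\beta$. Then*
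$$
\eta\mathbb E_\phi\sum_{\beta,\alpha}\omega_\beta\Big|\sum_{\gamma\text{ from }\alpha}K(\beta,\gamma)A(\gamma)\Big|^2
=\eta\sum_{\beta,\gamma}|K(\beta,\gamma)|^2\,\mathbb E_\phi\,\omega_\beta|A(\gamma)|^2+O(Nh^c).
$$
*For an upper bound, each factor $\eta\mathbb E_\phi|L_\alpha|^2$ on the right may be replaced by $r_\alpha$.*

*Proof.* Expand the square into pairs $(\gamma,\gamma')$. If some vertex belongs to only one of the two paths, Lemma 4.2(i) applies to it. There are at most $e^{C\lambda^2}$ terms, and the remaining factors are at most $e^{C\lambda^2}$. So these pairs contribute $O(h^\infty)$.

Otherwise $\gamma'$ is a reordering of $\gamma$ with the same initial vertex. Suppose $\gamma'\neq\gamma$. Fix $\beta$, the cubes and the permutation; there are $\lessapprox1$ choices of the last two. The expectation is a product of functions of single vertices. Including the powers of $\eta$, the product of their maxima is $\lessapprox h^{-b}$, by (4.2) and (4.5).

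Let $i+1$ be the first index at which the paths differ. The edge $\{\alpha_i,\alpha_{i+1}\}$ does not occur in $\gamma'$. With the other vertices fixed, the sum over $\alpha_i,\alpha_{i+1}$ is thus a bilinear form. Its matrix is zero or a block of $W$, so it is bounded by $C$ times a product of two $\ell^2$ norms.

We now count powers of $N$.

- The other $2k-1$ edges give $N^{-k+1/2}$.
- Without the two terminal factors of $K$ and $\bar K$, the two norms would give $N$ and the other vertices $N^{k-1}$.
- Each terminal factor gains $N^{-1/2}$, by Cauchy–Schwarz. Indeed, $\alpha_i$ carries neither of them and $\alpha_{i+1}$ carries at most one.

The total for each $\beta$ is $\lessapprox h^{-b}N^{-1/2}=O(h^c)$. Only the pairs $\gamma=\gamma'$ remain. By (4.2), the final replacement costs $\lessapprox N\eta h^{-b}$. ∎

### 4.4. Proof of Proposition 4.1

Let $\mathcal R=(H-z)\Psi-I$. Then
$$
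\|\Psi-G\|_1=\|G\mathcal R\|_1\le\big\|G|D-z|^{1/2}\big\|_2\,\|\mathcal R\|_w.
$$
Integrating in $E$, we find
$$
\mathbb E\big\|G|D-z|^{1/2}\big\|_2^2\le C\,\mathbb E\sum_{k,\alpha}|\psi_k(\alpha)|^2\Big(\lambda+\frac{|E_k-D_\alpha|}\eta\Big)\le CN\lambda.
$$
Here we used Lemma 2.3 for $|E_k-D_\alpha|\le1$, and $\|(H-D_\alpha)\varphi_\alpha\|^2\le C\eta$ for the rest. So it suffices to prove
$$
\|\mathcal R\|_w^2=o_P(N/\lambda). \tag{4.6}
$$
Writing $H-z=(D-\zeta)+\eta\Sigma+\varepsilon W$, we obtain $\mathcal R=\mathcal R_1+\mathcal R_2+\mathcal R_3+\mathcal R_4$, where
$$
\begin{aligned}
\mathcal R_1&=e^{-it_0(D-\zeta)}\sum_k(\theta_{k+1}-\theta_k)\Phi_{k+1},&
\mathcal R_2&=\sum_k\theta_k(\Phi_{k+1}+\varepsilon WL\Phi_k),\\
\mathcal R_3&=\sum_k\theta_k(\eta\Sigma L\Phi_k+\varepsilon WS\Phi_{k+1}),&
\mathcal R_4&=\varepsilon WS+\eta\Sigma\Psi_S.
\end{aligned}
$$
In what follows we omit errors $O(Nh^c)$. We repeatedly use that the two levels are independent given $E$.

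**Step 1: truncation.** Lemma 4.4 gives
$$
\mathbb E_\phi\|\mathcal R_1\|_w^2\le k_0^{-2}\sum_{|\gamma|\ge k_0}\varpi(\gamma)\sum_\beta|V_{\beta\alpha_k}|^2\,\mathbb E_\phi w_\beta.
$$
By (4.4), these paths have total weight $O_P(N/k_0)$. Hence the entries with $N|V_{\beta\alpha_k}|^2\le k_0^{1/2}$ contribute $O_P(N\lambda k_0^{-1/2})$ to the double sum. By (4.4) and (2.1), the others contribute $O_P(N\lambda k_0^{-c_0/2})$. Since $(2+c_0/2)(1-c_0/8)>2$,
$$
\|\mathcal R_1\|_w^2=O_P(N\lambda k_0^{-2-c_0/2})=o_P(N/\lambda).
$$

**Step 2: large entries and returns.** The entries of $\mathcal R_2$ are sums $\varepsilon\sum_\gamma K(\beta,\gamma)A(\gamma)$, with
$$
K=\theta_k\big(W_{\beta\alpha_k}-1_{\beta\not\sim\gamma}V_{\beta\alpha_k}\big).
$$
Only $\beta$ on the level opposite to $\alpha_k$ contribute. We split the sum into three parts.

*(a) $\beta\not\sim\gamma$.* By Lemma 4.4, (4.4) and (2.1), the mean square norm of this part is at most
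$$
C\sum_{\alpha,\beta}\rho_\alpha|(W-V)_{\beta\alpha}|^2\,\mathbb E_\phi w_\beta=O_P(N\lambda\Lambda^{-c_0})=O_P(N\lambda^{-2}).
$$

*(b) $\beta\sim\gamma$, but no vertex is within $h^b$ of $\beta$.* Apply Lemma 4.4. Let $\alpha=\alpha_i$ be the vertex whose cube is nearest to that of $\beta$. Then $i<k$, and the other cubes are independent of $(D_\alpha,D_\beta)$.

The sum over the part of the path preceding $\alpha$ is at most $e_\alpha/s$. The next edge contributes at most $\Lambda/N$. The sum over the rest, with endpoint $\alpha'$, is at most $2\pi\rho_{\alpha'}/s$. By (4.3), we obtain the bound
$$
\frac{C\Lambda}N\big(1+\max|\Sigma|\big)\sum_{\alpha\sim\beta}\mathbb E_\phi[w_\alpha w_\beta]\sum_{\alpha'}|W_{\beta\alpha'}|^2\rho_{\alpha'}.
$$
By (4.1), this is $O_P(N\Lambda^2\lambda^3\ell)=O_P(N\lambda^{-2})$.

*(c) Some vertex is within $h^b$ of $\beta$.* This vertex is not $\alpha_k$. Fix the sequence of cubes by the triangle inequality, and apply Lemma 4.3. The result is
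$$
\lessapprox\frac1N\sum_{|\alpha-\beta|\le h^b}J(\alpha,\beta)\le CN\Big(\vartheta h^{b(n-1)}+\frac1{N\eta}\Big)=O(Nh^c).
$$

**Step 3: short visits leading to a different site.** For a cube $\mathsf c$, let $Z^{\mathsf c}=W1_{\mathsf c}SV$. Then
$$
(\varepsilon WS\Phi_{k+1})_{\beta\alpha_0}=-\eta\sum_\gamma\sum_{\mathsf c\not\sim\gamma}Z^{\mathsf c}_{\beta\alpha_k}A(\gamma). \tag{4.7}
$$
We first treat the terms with $\beta\ne\alpha_k$. The cube $\mathsf c$ lies on the level opposite to $\beta$, so Lemma 4.3 applies once all cubes are fixed.

From $\|W\|\le C$ and (4.2), we get $\sum_\beta\mathbb E_\phi|Z^{\mathsf c}_{\beta\alpha}|^2\lessapprox t_0$. From Cauchy–Schwarz, (4.3) and (4.5), we get
$$
\mathbb E_\phi|Z^{\mathsf c}_{\beta\alpha}|^2\le\frac{9\Lambda}N\sum_{\alpha',\alpha''\in\mathsf c}|W_{\beta\alpha'}|^2\,\mathbb E_\phi w_{\alpha'}w_{\alpha''}\lessapprox1.
$$
Bound $\max_iJ(\alpha_i,\beta)$ by the sum over $i$. By (1.3), the indices $i<k$ contribute $\lessapprox N\eta t_0\vartheta=O(Nh^c)$.

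For $i=k$, let $d=h^{1-1/n}$. Use the entrywise bound when $|\beta-\alpha_k|\le d$, and the summed bound otherwise. The contribution is
$$
\lessapprox N\eta\vartheta\,(Nd^{n-1}+t_0/d)\le2N\eta\vartheta h^{-2+2b}\le2N(\vartheta h^b)^2=O(Nh^c).
$$

**Step 4: the self-energy.** By (4.7), what remains of $\mathcal R_3$ is
$$
\eta\Big(\Xi\Psi_L+\sum_{\mathsf c}\operatorname{diag}(Z^{\mathsf c})\,\Psi_L^{\mathsf c}\Big),\qquad
\Xi_\alpha=\Sigma_\alpha-\sum_{\mathsf c}Z^{\mathsf c}_{\alpha\alpha}. \tag{4.8}
$$
Here $\Psi^{\mathsf c}_L$ is the part of $\Psi_L$ coming from paths with $\mathsf c\sim\gamma$. By the definition of $V$,
$$
Z^{\mathsf c}_{\alpha\alpha}=\sum_{\beta\in\mathsf c}|V_{\alpha\beta}|^2S_\beta,\qquad
|Z^{\mathsf c}_{\alpha\alpha}|\le y_{\mathsf c}:=\frac{3\Lambda}N\sum_{\beta\in\mathsf c}w_\beta.
$$
By (4.1), $\mathbb E\sum y_{\mathsf c}^2\le C\Lambda^2\lambda^2\ell$. By (4.2), $\mathbb E_\phi\Xi_\alpha=O(\eta\sigma^{-3})$.

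Divide the cubes into a bounded number of classes of independent cubes. In each class, symmetrize and apply the maximal inequality for $O(N)$ Rademacher sums. This gives
$$
\mathbb E_\phi\max_\alpha|\Xi_\alpha|\le C\lambda^{1/2}\,\mathbb E_\phi\Big(\sum y_{\mathsf c}^2\Big)^{1/2}+O(h^c).
$$
Lemma 4.4 and (4.4) give
$$
\eta\|\Psi_L\|_2^2=O_P(N),\qquad\eta\sum_{\mathsf c}\|\Psi_L^{\mathsf c}\|_2^2=O_P(k_0N).
$$
Use $w_\beta\le C/\eta$ and Cauchy–Schwarz in $\mathsf c$. The squared $w$-norm of (4.8) is then $O_P(N\Lambda^2\lambda^3\ell)=O_P(N\lambda^{-2})$.

**Step 5: the last term.** Lemma 4.3 without $w_\beta$, together with (4.2), gives
$$
\mathbb E_\phi\|\Psi_S\|_2^2\lessapprox Nt_0. \tag{4.9}
$$
Both terms of $\mathcal R_4$ therefore have mean square $w$-norm $\lessapprox N\eta t_0=O(Nh^c)$. This proves (4.6). ∎

## 5. Correspondence with the jump process

### 5.1. Convergence of the rate equation

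Define
$$
(\mathcal L_hv)_\alpha=2\pi\sum_\beta|V_{\alpha\beta}|^2\rho_\beta\,(v_\beta-v_\alpha),\qquad u^h=(s-\mathcal L_h)^{-1}g.
$$
Then $eu^h=g+\mathcal T(eu^h)$, so
$$
\frac1{2\pi N}\sum_\gamma f(\alpha_k)\varpi(\gamma)g(\alpha_0)=\frac1N\sum_\alpha\rho_\alpha f(\alpha)u_\alpha^h. \tag{5.1}
$$

**Lemma 5.1.** *The integral of (5.1) over $E\in\mathbb R$ tends to $\mathcal C(F)$ in probability.*

*Proof.* Let $\|v\|_h=\int N^{-1}\sum\rho_\alpha|v_\alpha|\,dE$. The generator $\mathcal L_h$ is reversible with respect to $\rho$. Hence, for smooth $v$ on $\mathcal B$,
$$
s\|u^h-v\|_h\le\|g-sv+\mathcal L_hv\|_h. \tag{5.2}
$$
We claim that the right side tends in probability to $\|g-sv+\mathcal Lv\|_{L^1}$.

For $\alpha\in B_j$, let $\Theta(\alpha,\cdot)$ be the image under $p_{3-j}$ of the measure $2\pi|q|^2(v\circ\mathbf a_{3-j}-v(\alpha))\,d\theta$ on $\mathbb T_j(\alpha)$. By Section 2.2, $\Theta\in L^1(\mathcal B\times\mathbb R)$ and $\mathcal Lv(\alpha)=\Theta(\alpha,F(\alpha))$. Let $\Theta_\sigma$ be its Gaussian mollification in energy, with variance $\sigma^2$.

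By (2.1), replacing $V$ by $W$ in (5.2) costs $O(\Lambda^{-c_0})$ in the mean. Now apply Proposition 2.1(i) and pass from Riemann sums to integrals. Both errors are $O_P(h^{1/2}\sigma^{-C})$. The right side of (5.2) becomes
$$
\iint\big|g-sv+\Theta_\sigma(\alpha,F(\alpha)+\sigma y)\big|\,\frac{e^{-y^2/2}}{\sqrt{2\pi}}\,dy\,d\alpha+o_P(1).
$$
On $B_j$, the function $\Theta$ does not depend on $F_j$. Average over the constant coefficient of $F_j$. Continuity of translations in $L^1$ then allows us to replace $\Theta_\sigma(\alpha,F+\sigma y)$ by $\Theta(\alpha,F)$. This proves the claim.

The function $u=(s-\mathcal L)^{-1}g$ is bounded. It is a bounded almost everywhere limit of functions $v$ from a fixed countable family of smooth functions. By dominated convergence, $\mathcal Lv\to\mathcal Lu$ in $L^1$. Every sequence $h\to0$ has a subsequence along which the claim holds almost surely for the whole family. Since $\int\rho_\alpha\,dE=1$, the lemma follows from (5.2). ∎

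### 5.2. Proof of Proposition 3.1

By linearity, assume $0\le f,g\le1$. Put
$$
[X]^2=\frac\eta{2\pi N}\sum_{\beta,\alpha}f(\beta)|X_{\beta\alpha}|^2g(\alpha).
$$
By Plancherel's formula, $\mathcal C_h(F+\sigma\phi)=\int_{\mathbb R}[G]^2\,dE$.

**Step 1: uniform integrability.** We have
$$
[G]^2\le\frac\eta N\sum_{k,\alpha}\frac{|\psi_k(\alpha)|^2}{|E_k-z|^2}.
$$
For $y\ge1$, the terms with $|E_k-D_\alpha|>y\eta$ have total mean $O(1/y)$, by Lemma 2.3. The others sum to at most $Cy^2N^{-1}\sum\eta w_\alpha^2$. For fixed $y$, this is bounded in $L^2$, by Lemma 2.2, (1.3) and $N\eta\ge1$. So $[G]^2$ is uniformly integrable in $(F,\phi,E)$.

**Step 2: restriction to the energy shell.** Let $\Psi'$ be the part of $\Psi_L$ coming from paths all of whose cubes meet $\{|F-E|\le\ell\}$. Any other path has a vertex with $r_\alpha=O(h^\infty)$. So Lemma 4.4 and (4.9) give $[\Psi-\Psi']=o_P(1)$.

By Proposition 4.1 and $\|G\|\le C/\eta$, the scalar product of $G-\Psi$ with $G$, for the seminorm $[\,\cdot\,]$, is $o_P(1)$. Cauchy–Schwarz then gives
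$$
[G]^2\le[\Psi']^2+o_P(1).
$$
By Lemma 4.4, $\mathbb E_\phi[\Psi']^2$ is at most (5.1), up to $O(h^c)$.

**Step 3: averaging in energy.** Given $F$, the matrices $\Psi'(E)$ and $\Psi'(E')$ are independent when $|E-E'|\ge C_F\ell$. For fixed $y$, the conditional variance of $\int_{-E_*}^{E_*}\min([\Psi']^2,y)\,dE$ therefore tends to zero. Step 2 and Lemma 5.1 yield
$$
\int_{-E_*}^{E_*}\min([G]^2,y)\,dE\le\mathcal C(F)+o_P(1).
$$
Step 1 removes the truncation at $y$. On the event $\|H\|\le E_*-1$, the energies $|E|>E_*$ contribute $O(\eta)$. Taking $E_*$ large, we obtain
$$
\mathcal C_h(F+\sigma\phi)\le\mathcal C(F)+o_P(1).
$$

**Step 4: conservation of mass.** For $f=1$, the left side tends to $s^{-1}\int g$ by unitarity, and $\mathcal C(F)$ has the same value. Applying the upper bound to $1-f$ thus gives the matching lower bound. We conclude by Lemma 3.2. ∎

### 5.3. Proof of the main theorems

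We return to $D_\alpha=F(\alpha)$.

*Proof of Theorem 3.* For complex $u\in C(\mathcal B)$, the function
$$
T\mapsto N^{-1}\operatorname{tr}\big(u^*e^{-iTH/\eta}ue^{iTH/\eta}\big)
$$
is the Fourier transform of a positive measure whose mass tends to $\|u\|^2$. The function $\langle e^{|T|\mathcal L}u,u\rangle$ is the Fourier transform of a positive measure of mass $\|u\|^2$.

From any sequence $h\to0$, extract a subsequence along which Proposition 3.1 holds almost surely for all rational $s>0$. The Stieltjes transforms of the measures then converge. As the masses converge, the measures converge weakly, and their Fourier transforms converge locally uniformly. Polarization finishes the proof. ∎

*Proof of Theorem 2.* For real $f=g$,
$$
s\,\mathcal C_h(F)=\frac1N\sum_{k,k'}|\langle f\psi_k,\psi_{k'}\rangle|^2\frac{s^2}{s^2+(E_k-E_{k'})^2/\eta^2}.
$$
Keep the terms $k=k'$, apply Proposition 3.1, and let $s\to0$. This gives
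$$
N^{-1}\sum_k|\langle f\psi_k,\psi_k\rangle|^2\le\|\mathsf Pf\|^2+o_P(1). \tag{5.3}
$$
Since $C(\mathcal B)$ is separable, (5.3) also holds when $f$ depends measurably on $F$.

Let $A^\circ$ be the off-diagonal part of the matrix of $a^w$. The numbers $\langle A^\circ\psi_k,\psi_k\rangle$ are the diagonal entries, in the basis $(\psi_k)$, of
$$
\mu\int_0^{1/\mu}e^{itH}A^\circ e^{-itH}\,dt.
$$
By Lemma 2.3, replacing $H$ by $D$ changes this matrix by one of mean square Hilbert–Schmidt norm $O(N\eta/\mu)$. After the replacement, Lemma 2.2 bounds the mean square norm by
$$
\sum_{\alpha\ne\beta}|A^\circ_{\alpha\beta}|^2\,\mathbb E\min\Big(1,\frac{4\mu^2}{|D_\alpha-D_\beta|^2}\Big)\le CN\mu/h.
$$
Take $\mu=(\eta h)^{1/2}$ and use Proposition 2.1(i). We obtain
$$
N^{-1}\sum_k|\langle(a^w-\bar a)\psi_k,\psi_k\rangle|^2=o_P(1). \tag{5.4}
$$
Together with (5.3), this proves (i).

For (ii), choose a real $\chi_I\in C_c(I)$ equal to one on $I'$. By property (a), $\langle a\rangle_E$ is continuous on $I$. So $f=\chi_I(F)(\bar a-\langle a\rangle_F)$ is continuous, and $\mathsf Pf=0$ by property (b). Since $\|(D-E_k)\psi_k\|\le C\varepsilon$, we have, uniformly in $k$,
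$$
\langle f\psi_k,\psi_k\rangle=\chi_I(E_k)\big(\langle\bar a\psi_k,\psi_k\rangle-\langle a\rangle_{E_k}\big)+o(1).
$$
Now (5.3) and (5.4) give (ii). ∎

## Appendix A. Overlaps of torus states

We prove Proposition 2.1. Let $g_X$, $X\in\mathbb R^{2n}$, be the standard coherent states. We use Egorov's theorem and the functional calculus [Zw], together with the estimate [Ta]
$$
|\langle Ug_X,g_Y\rangle|\le C_M\big\langle(Y-\kappa(X))/\sqrt h\big\rangle^{-M}\quad\text{for every }M. \tag{A.1}
$$
The same estimate holds for $q^w$, with $\kappa$ the identity. On the first level,
$$
|\langle\varphi_\alpha,g_X\rangle|^2=\prod_l\frac{e^{-y_l}y_l^{m_l}}{m_l!}\le C\prod_l\frac{e^{-(\sqrt{y_l}-\sqrt{m_l})^2}}{\sqrt{1+m_l}},\qquad
y_l=\frac{a_{1,l}(X)}h,\quad m_l=\frac{\alpha_l}h-\frac12. \tag{A.2}
$$

*Proof of (i).* By (A.2), the Husimi measure of $\varphi_\alpha$ is invariant under the torus action, and its mean distance from $\mathbb T_1(\alpha)$ is $O(\sqrt h)$. Weyl and anti-Wick quantizations differ by $O(h)$. This gives the first assertion on level 1, and Egorov's theorem gives it on level 2.

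For the second assertion with $j=1$, apply the first to $q^w(1_Bf)(\mathbf A_2)(q^w)^*$. By the support condition on $q$, the function $1_B$ may be replaced by a smooth cutoff. All remainders involve finitely many derivatives of $f$. The case $j=2$ is symmetric. ∎

*Proof of (ii).* Let $\Omega$ be a small compact neighborhood of $\operatorname{supp}q$, and let $\mathbf a=(\mathbf a_1,\mathbf a_2)$. Its Jacobian is $\pm\Delta$. By Condition 1, the set $\Omega_\delta=\Omega\cap\{|\Delta|\le\delta\}$ has measure $O(\delta^c)$.

Around each point of $\Omega\setminus\Omega_\delta$, the map $\mathbf a$ is injective on a ball of radius $c\delta$. Hence the image of Lebesgue measure on $\Omega\setminus\Omega_\delta$ has density at most $C\delta^{-2n-1}$. Optimizing in $\delta$ gives, for every measurable set $\mathcal Z$,
$$
|\Omega\cap\mathbf a^{-1}(\mathcal Z)|\le C|\mathcal Z|^c. \tag{A.3}
$$

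Assume $\ell\le\delta^2$. Let $\mathcal Z_0$ be the union of $\mathbf a(\Omega_\delta)$ and of the points of $B\times B$ having a coordinate at most $\delta$. Let $\mathcal Z$ be its $3\ell$-neighborhood. Cover $\Omega_\delta$ by $O(\delta^{-2n})$ balls of radius $\delta$ centered in it. The image of each has diameter $O(\delta)$ and lies in a slab of thickness $O(\delta^{1+1/(2n)})$. Thus $|\mathcal Z|\le C\delta^{1/(2n)}$.

Suppose $(\alpha,\beta)$ is at distance at least $\ell$ from $\mathcal Z_0$. Insert the coherent state resolution of the identity into $W_{\alpha\beta}$. By (A.1) and (A.2),
$$
|W_{\alpha\beta}|\le C(h\delta)^{-n/2}\int_\Omega\Big\langle\frac{\mathbf a(X)-(\alpha,\beta)}{\sqrt h}\Big\rangle^{-M}dX+O(h^\infty).
$$
The set $\Omega_\delta$ contributes $O((\sqrt h/\ell)^M)$ to the integral, and the rest contributes $O(h^n\delta^{-2n-1})$. Hence $N|W_{\alpha\beta}|^2\le C_1\delta^{-5n-2}$.

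For bounded $\Lambda$, (2.1) follows from $\|W\|_2^2\le CN$. For large $\Lambda\le1/\ell$, choose $\delta$ by $C_1\delta^{-5n-2}=\Lambda$; then $\ell\le\delta^2$. Every pair of cubes that is not $\Lambda$-flat lies within $2\ell$ of $\mathcal Z_0$. Majorize the indicator of their union by a function supported in $\mathcal Z$ and smooth at scale $\ell$. By (i) and (A.3), the sum in (2.1) is at most
$$
CN|\mathcal Z|^c+CNh^{1/2}\ell^{-C}\le CN\Lambda^{-c_0},
$$
for some $c_0>0$ depending only on $n$ and on Condition 1. ∎
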